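\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[On Isolated Flats in Analytic Manifolds]
{On Isolated Flats in Analytic Manifolds\\ of Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the flats of closed real analytic manifolds of nonpositive curvature in all dimensions. We show that the fundamental group of such a manifold is hyperbolic relative to virtually abelian subgroups if and only if it contains neither $F_2\times\Z$ nor an irreducible cocompact lattice of higher rank.
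\end{abstract}
\maketitle

\section{Introduction}

Let $M=X/\Gamma$ be a closed manifold of nonpositive curvature. A basic problem is to decide how much of the pattern of flats in $X$ is visible in the subgroups of $\Gamma$. In~\cite{BS} Bangert and Schroeder proved that if the metric is real analytic and $X$ contains a $k$-flat, then $\Gamma$ contains $\Z^k$. In particular, for analytic metrics $\Z^2$ is the only obstruction to the hyperbolicity of $\Gamma$.

After the spaces without flats, the simplest ones are those with isolated flats. Hruska and Kleiner showed in~\cite{HK} that $X$ has isolated flats exactly when $\Gamma$ is hyperbolic relative to virtually abelian subgroups. Two kinds of subgroups obstruct this. One is $F_2\times\Z$, where $F_2$ is the free group of rank two. The other is a \emph{higher rank lattice}, by which we mean an irreducible cocompact lattice in a connected semisimple Lie group of real rank at least two, with trivial center and no compact factors. The second obstruction does not reduce to the first, since a torsion free irreducible cocompact lattice in $PSL_2(\R)\times PSL_2(\R)$ has abelian centralizers. So the theorem of Bangert and Schroeder leads to the following question.

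\medskip
\noindent{\bf Question.} For a closed analytic manifold of nonpositive curvature, are these the only obstructions to having isolated flats?
\medskip

The corresponding question has a positive answer for Coxeter groups, by Caprace~\cite{Ca}, and for virtually cocompact special groups, by Genevois~\cite{Ge}. In both classes only $F_2\times\Z$ is needed. For analytic manifolds of dimension at most four the answer can be read off from Schroeder's description of their flats~\cite{Sch}. To our knowledge it was open in all higher dimensions, where the examples of Abresch and Schroeder~\cite{AS} show that the pattern of flats can be rich. We give a positive answer in every dimension.

\begin{thm}\label{T:main}
Let $M=X/\Gamma$ be a closed real analytic manifold of nonpositive sectional curvature. The following are equivalent.
\begin{enumerate}[\upshape i.]
\item The parallel set of every geodesic in $X$ is flat.
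\item The maximal flats of dimension at least two form a locally finite family in $X$.
\item $\Gamma$ is hyperbolic relative to virtually abelian subgroups.
\item $\Gamma$ contains neither $F_2\times\Z$ nor a higher rank lattice.
\end{enumerate}
\end{thm}

In (iii) we allow the family of subgroups to be empty, or to consist of $\Gamma$ when $M$ is flat. The main step is the following closing theorem, in which no periodicity is assumed.

\begin{thm}\label{T:closing}
Let $M$ be as above. If $X$ contains a complete totally geodesic submanifold isometric to $\R\times Y$ with $Y$ not flat, then $\Gamma$ contains $F_2\times\Z$ or a higher rank lattice.
\end{thm}

Condition (iii) is a quasi-isometry invariant by~\cite{Dr}. So we obtain the following.

\begin{cor}
If $M$ has a maximal flat of dimension at least two which is not closed, or infinitely many which are closed, then $\Gamma$ contains $F_2\times\Z$ or a higher rank lattice. Among fundamental groups of closed analytic manifolds of nonpositive curvature, containing a subgroup of one of these two kinds is a quasi-isometry invariant.
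\end{cor}

We do not claim a description of all flats when such subgroups are present.

The use of subanalytic families of flats together with a closing lemma is due to Bangert and Schroeder~\cite{BS}. Analytic families of totally geodesic submanifolds are also central in the work of Filip, Fisher and Lowe~\cite{FFL}. To find the lattice we construct a compact family of flats on which $\R^k$ acts, and show that its frame bundle has a large group of local symmetries. The idea of deriving homogeneity from a smooth invariant splitting comes from the rigidity theory of Anosov flows and actions, see~\cite{BFL, SV}.

Section~\ref{S:background} collects the background. In section~\ref{S:flat} we treat the simple case of flat parallel sets. In section~\ref{S:parallel} we find a parallel set with a cocompact isometry group, and in section~\ref{S:family} we use it to build the family of flats. The symmetries are constructed in section~\ref{S:frames}, and both theorems are proved in section~\ref{S:lattice}.

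\section{Definitions and Background}\label{S:background}

Throughout, $M=X/\Gamma$ is as in Theorem~\ref{T:main}. Our general references are~\cite{BGS, BH}. A \emph{subspace} is a complete connected totally geodesic submanifold of $X$, and a \emph{flat} is a flat subspace of positive dimension. A flat is \emph{closed} if its stabilizer in $\Gamma$ acts cocompactly on it. Members of a locally finite $\Gamma$-invariant family of flats are closed.

The union of the flats parallel to a flat $L$ is its \emph{parallel set} $P(L)$, which splits as $L\times Y$. Every flat containing a parallel of $L$ lies in $P(L)$. A flat within bounded distance of a subspace is parallel to a flat in that subspace. Since the metric is analytic, $P(L)$ is a subspace, and so is the set $\Min(z)$ of minimal displacement of any $z\in\Gamma$.

A \emph{Jacobi field along a subspace} is a vector field along it which is a Jacobi field along each of its geodesics. Its tangential and normal parts are again Jacobi fields, and its length is a convex function.

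\begin{lem}\label{L:jacobi}
\begin{enumerate}[\upshape i.]
\item Let $J$ be a Jacobi field along a subspace $L\times Y$, with $L$ flat. If $J$ is bounded on one $L\times\{y_0\}$, then it is parallel along every $L\times\{y\}$.
\item If the normal variation fields of a smooth path of flats are bounded, then these flats are parallel.
\item If $(P_s,x_s)$ is a smooth path of pointed subspaces, then for small $s$ there are isometries $f_s\colon P_0\to P_s$ with $f_s^{-1}(x_s)\to x_0$ as $s\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), choose $y'$ so that $y$ is the midpoint of $y_0$ and $y'$. Then $2|J(a,y)|\le |J(2a,y_0)|+|J(0,y')|$. So $J$ is bounded on $L\times\{y\}$, and bounded Jacobi fields are parallel.

For the other two statements, move points with the normal variation field. In (ii) this field has constant length on each flat, so all points move a bounded distance. In (iii) the motion is defined near $x_0$. It preserves the induced metrics, because the second fundamental forms vanish. A local isometry between analytic Hadamard manifolds extends to a global one.
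\end{proof}

We use the standard properties of subanalytic sets~\cite{BM}. The common zero set of any family of analytic functions on a manifold is an analytic set. In compact analytic manifolds, subanalytic sets are closed under Boolean operations, closures and projections, and each is a union of open simplices of a finite triangulation. The points at which a compact subanalytic set $A$ is not an analytic manifold of dimension $\dim A$ form a compact subanalytic set of smaller dimension.

\begin{lem}\label{L:minimal}
Let $A\neq\emptyset$ be a compact subanalytic set, invariant under a collection of analytic local diffeomorphisms of the ambient manifold. Then $A$ contains a nonempty invariant compact analytic submanifold which has no proper nonempty invariant compact subanalytic subset.
\end{lem}

\begin{proof}
Consider the nonempty invariant compact subanalytic subsets of least dimension. Their singular sets are invariant and hence empty. Take one with the fewest components.
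\end{proof}

We call such a submanifold \emph{minimal}. Next we record what the absence of $F_2\times\Z$ implies. We use that amenable subgroups of $\Gamma$ are finitely generated and virtually abelian~\cite{AB}. We also use that the fundamental group of a closed nonflat manifold of nonpositive curvature contains $F_2$~\cite{BE}. By Bieberbach's theorem, a subgroup of $\Gamma$ preserving a flat is virtually abelian.

\begin{lem}\label{L:groups}
Suppose that $\Gamma$ does not contain $F_2\times\Z$, and let $H$ be a subgroup of $\Gamma$.
\begin{enumerate}[\upshape i.]
\item For $z\neq1$ the set $\Min(z)$ is flat, and the centralizer of $z$ is virtually abelian.
\item If $H$ commensurates a nontrivial amenable subgroup of $\Gamma$, then $H$ preserves a flat.
\item If $H$ preserves the parallel class of a flat $C$, and $C$ lies within bounded distance of an $H$-orbit, then $H$ preserves a flat.
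\end{enumerate}
\end{lem}

\begin{proof}
The centralizer of $z$ acts cocompactly on $\Min(z)$. If $\Min(z)$ were not flat, the centralizer would contain $F_2$, and hence $F_2\times\langle z\rangle$. This proves (i).

For (ii), choose an abelian subgroup $A$ of finite index in the given subgroup such that $\Min(A)=\bigcap_{z\in A}\Min(z)$ has the largest dimension. It is a flat by (i) and the Flat Torus Theorem. For $h\in H$ the flat $\Min(A\cap hAh^{-1})$ contains both $\Min(A)$ and $h\Min(A)$, so all three are equal.

For (iii) we use an argument of Auslander. Write $P(C)=C\times Y'$. Then $H$ is discrete in $\Isom(C)\times\Isom(Y')$. Let $\pi\colon H\to O(\dim C)\times\Isom(Y')$ forget the translation part. For a neighborhood $\Omega$ of the identity let $\Delta_\Omega$ be generated by $\pi^{-1}(\Omega)$. Infinitely many elements of $H$ are mapped by $\pi$ into one compact set, so $\Delta_\Omega\ne1$.

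If $\Omega$ is small, a dilation of $C$ conjugates any finite subset of $\pi^{-1}(\Omega)$ into a Zassenhaus neighborhood. So $\Delta_\Omega$ is locally nilpotent, and hence virtually abelian. Choose such an $\Omega$ with $\Delta_\Omega$ of least rank. Every $H$-conjugate of $\Delta_\Omega$ contains $\Delta_{\Omega'}$ for some $\Omega'\subset\Omega$. So $H$ commensurates $\Delta_\Omega$, and (ii) applies.
\end{proof}

\section{Flat Parallel Sets}\label{S:flat}

Let $k\geq2$ be the largest integer such that some $(k-1)$-flat has a nonflat parallel set. If there is no such flat, put $k=1$. A flat of dimension at least $k$ then lies in a unique maximal flat, namely its parallel set. In particular, if it is within bounded distance of a maximal flat, it is contained in that flat. We call a maximal flat \emph{large} if its dimension exceeds $k$.

The next lemma is the half-space argument familiar from the theory of isolated flats, compare~\cite{HK}. Convergence is uniform on compact sets.

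\begin{lem}\label{L:exit}
Let $C$ be a flat and $m\ge2$. Let $F_i$ be $m$-flats converging to an $m$-flat in $C$, none of them within bounded distance of $C$. Then some limit $C'$ of $\Gamma$-translates of $C$ contains an $(m-1)$-flat $L$ with $P(L)\supsetneq C'$.
\end{lem}

\begin{proof}
The set $\{y\in F_i\mid d(y,C)\le1\}$ is a proper closed convex subset of $F_i$. It contains a ball of radius $r_i\to\infty$ which touches its boundary at a point $y_i$. Translate $y_i$ into a compact set and pass to a limit. We obtain an $m$-dimensional half-space on which $d(\cdot,C')\le1$, with equality at a boundary point. By convexity the boundary has constant distance $1$ from $C'$. Take for $L$ its projection to $C'$.
\end{proof}

\begin{prop}\label{P:large}
The large flats form a locally finite family. In particular they are closed.
\end{prop}

\begin{proof}
We use descending induction on the dimension $m>k$. Suppose that distinct maximal $m$-flats $F_i$ converge, and let $C$ be the maximal flat containing the limit. We may assume $F_i\neq C$, so Lemma~\ref{L:exit} applies. Since $m-1\ge k$, the resulting $P(L)$ is flat, and so $C'$ is not maximal.

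If $\dim C>m$, then $C'$ is a translate of $C$ by induction, which is a contradiction. This shows that limits of maximal $m$-flats are maximal. So $C'$ is also maximal when $\dim C=m$, and we have a contradiction again.
\end{proof}

For $k=1$ this is the implication (i)$\Rightarrow$(ii) of Theorem~\ref{T:main}.

\section{Parallel Sets of Maximal Dimension}\label{S:parallel}

\emph{From here until the end of the proof of Theorem~\ref{T:closing} we assume that $k\ge2$ and that $\Gamma$ does not contain $F_2\times\Z$.}

Let $d$ be the largest dimension of a nonflat subspace $L\times Y$ with $L$ a $(k-1)$-flat. Every such subspace of dimension $d$ equals $P(L)$. By the choice of $k$, its factor $Y$ has no Euclidean factor.

\begin{lem}
There is such a subspace $P=L\times Y$ of dimension $d$ for which $G=\Isom(Y)$ acts cocompactly on $Y$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the set of tangent planes to these subspaces, in the Grassmann bundle of $M$. Being totally geodesic, having prescribed vectors extend to parallel fields, and being flat are analytic conditions on a frame. So $\mathcal V$ is subanalytic.

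It is also compact. Otherwise such subspaces $P_i$ converge to a flat of dimension $d>k$, which lies in a large flat $C$. Choose convergent base points $x_i\in P_i$. Since $P_i\not\subset C$, some $k$-flat of $P_i$ through $x_i$ is not contained in $C$, and so is not within bounded distance of $C$. By Lemma~\ref{L:exit} and Proposition~\ref{P:large}, some $(k-1)$-flat has a parallel set strictly containing $C$. That set is nonflat and has dimension greater than $d$, which is impossible.

The set $\mathcal V$ is invariant under the flows of horizontal lifts of local analytic sections of the tautological bundle. By Lemma~\ref{L:minimal} it contains a connected compact manifold $V$ which is a union of tangent lifts of subspaces. Let $P$ be one of these subspaces. By Lemma~\ref{L:jacobi}(iii) all of them are isometric to $P$, and the base point defines a continuous surjection $V\to P/\Isom(P)=Y/G$.
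\end{proof}

We fix this $P$. No proper subspace of $Y$ is $G$-invariant. So if the identity component $G^0$ has a bounded orbit, then its fixed set is all of $Y$, and $G$ is discrete.

\begin{lem}\label{L:nondiscrete}
If some isometric copy $L\times Y$ of $P$ which is a subspace of $X$ contains a closed flat $F=L\times F'$, then $G$ is not discrete.
\end{lem}

\begin{proof}
A subgroup $\Z^{\dim F}\subset\Gamma$ translates $F$, and so preserves $P(L)$. If $G$ is discrete, the image of this subgroup in $G$ has rank at most $\dim F'$. Then some $z\ne1$ translates $L$ and acts trivially on $Y$. So $\Min(z)$ contains $L\times Y$, contrary to Lemma~\ref{L:groups}(i).
\end{proof}

\begin{lem}
The manifold $Y$ contains no $2$-flat.
\end{lem}

\begin{proof}
The maximal flats of $Y$ of dimension at least two correspond to large flats of $X$. So they form a locally finite $G$-invariant family, and no two of them contain parallel lines. Suppose that the family is nonempty. Then it has two different members $F'$ and $F''$, and $G^0$ preserves both.

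Consider a nonempty sublevel set of $d(\cdot,F'')$ in $F'$. If it contained a ray, then translating distant points of the ray into a compact set by $G$ would produce two different members with parallel lines. So this convex set is bounded. It is $G^0$-invariant, and hence $G$ is discrete. This contradicts Lemma~\ref{L:nondiscrete}, since $L\times F'$ is closed.
\end{proof}

It follows that $Y$ is Gromov hyperbolic, and that it has no pair of distinct parallel geodesics. The cocompact group $G$ contains an element $\gamma$ translating a geodesic $c$ in the positive direction. Let $G_c$ be the group of isometries which preserve $c$ and its orientation. It is an extension of $\Z$ or $\R$ by a compact group.

Let $\mathfrak u$ be the space of Killing fields $\zeta$ with $\Ad(\gamma^{-n})\zeta\to0$ as $n\to\infty$. Equivalently, $\zeta$ tends to zero on the unit balls about $c(t)$ as $t\to\infty$. So $\mathfrak u$ is a nilpotent subalgebra normalized by $G_c$. Let $U$ be the corresponding connected Lie group. A nonzero element of $\mathfrak u$ does not preserve $c$, since a Killing field tangent to $c$ has a $1$-jet of constant norm along $c$.

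\begin{lem}\label{L:U}
If $G$ is not discrete, then $U\ne1$, after possibly reversing $c$ and $\gamma$.
\end{lem}

\begin{proof}
If $G^0$ preserved $c$, it would preserve all translates of $c$. It would then fix three points at infinity and have bounded orbits. So for some Killing field $\zeta$ the isometry $\exp\zeta$ moves an endpoint of $c$.

Let $c(t)$ tend to that endpoint. The path $s\mapsto\exp(s\zeta)c(t)$, $0\le s\le1$, stays at distance $|t|-O(1)$ from $c(0)$, while the geodesic joining its ends passes within $O(1)$ of $c(0)$. By hyperbolicity its length $|\zeta(c(t))|$ grows exponentially. Hence $\Ad(\gamma)$ has an eigenvalue off the unit circle.
\end{proof}

We make this choice of orientation from now on.

\section{A Compact Family of Flats}\label{S:family}

Identify $L$ with $\R^{k-1}$ and $L\times c$ with $\R^k$. The totally geodesic isometric immersions $f\colon P\to M$ form a compact analytic subset of the bundle of orthonormal $d$-frames of $M$. The amenable group
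\[
D=\R^{k-1}\times(U\rtimes G_c)
\]
acts on this set by precomposition. Each element acts as a parallel transport followed by a rotation, and so extends to an analytic diffeomorphism of the frame bundle. Let $\widehat N$ be a minimal $D$-invariant submanifold of this set.

The group $G_c$ acts on $\R$ through its translation of $c$. It acts freely and properly on $\widehat N\times\R$, and
\[
N=(\widehat N\times\R)/G_c
\]
is a compact analytic manifold, which is connected by minimality. To $(f,s)$ we associate the image under $f$ of the standard frame of $L\times c$ at $(0,c(s))$. Since a lift of $f$ has image $P(f(L))$, this map is injective on $N$. Thus a point of $N$ is a parametrized $k$-flat $F$ of $X$, modulo $\Gamma$, and $P(F)=F$. Translations give an analytic locally free action $\varphi$ of $\R^k$ on $N$. A tangent vector of $N$ gives a Jacobi field along $F$.

\begin{lem}\label{L:bounded}
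A tangent vector of $N$ is determined by its Jacobi field along $F$. If the part of this field normal to $F$ is bounded, then that part is zero.
\end{lem}

\begin{proof}
A tangent vector of $\widehat N$ is a Jacobi field along $P$ whose tangential part is a Killing field. Consider those vectors whose normal part is parallel in the directions of $L$. They form the kernel of an analytic quadratic form, obtained by integrating over a unit ball. The dimension of this kernel is $D$-invariant, so it is constant by minimality.

Along an integral curve $f_s$ of a section of this subbundle, the flats $f_s(L\times\{y\})$ are parallel by Lemma~\ref{L:jacobi}(ii). So their parallel sets $f_s(P)$ coincide, and the normal part is zero.

Now suppose that the part normal to $F$ is bounded on $F$. By Lemma~\ref{L:jacobi}(i) and the above, the field comes from a Killing field of $P$. Its $Y$-component is bounded along $c$. The flow of that component moves $c$ to parallel geodesics, and therefore preserves $c$. Both statements follow.
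\end{proof}

We identify tangent vectors with Jacobi fields and use the analytic Riemannian metric
\[
\|J\|^2=\int_{B}|J|^2
\]
on $N$, where $B$ is the unit ball of $F$ about the base point. The function $a\mapsto\|d\varphi_aJ\|$ is convex on $\R^k$.

\begin{prop}\label{P:split}
There are distinct hyperplanes $\Pi_1,\dots,\Pi_r$ of $\R^k$ and an invariant analytic splitting
\[
TN=E_0\oplus E_1\oplus\dots\oplus E_r,
\]
where $E_0$ consists of the fields tangent to $F$, and $E_j$ for $j\geq1$ of the normal fields parallel along $\Pi_j$. Put $E=E_1\oplus\dots\oplus E_r$.
\begin{enumerate}[\upshape i.]
\item If $v\notin\bigcup\Pi_j$, no nonzero field in $E$ is bounded on a line of direction $v$.
\item Let $i,j\ge1$ be different. An analytic tensor which is invariant under $\Pi_j$, and has one argument in $E_i$ and all other arguments in $E_j$, is zero.
\end{enumerate}
\end{prop}

\begin{proof}
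Let $\mu$ be an ergodic $D$-invariant probability measure on $\widehat N$. It induces an $\R^k$-invariant finite measure on $N$. The smallest analytic zero set containing the support of $\mu$ is $D$-invariant, and so equals $\widehat N$. Therefore an analytic identity which holds almost everywhere on $N$ holds everywhere.

By the Oseledets theorem for $\R^k$-actions~\cite{KK}, almost every tangent space is a sum of subspaces on which $\frac1t\log\|d\varphi_{ta}J\|\to\chi(a)$, with $\chi$ linear. If $\chi\ne0$, such a field $J$ decays along every ray on which $\chi<0$. So it is normal, and by convexity it is bounded on $\ker\chi$. Hence it is parallel along $\ker\chi$.

We claim that the fields with $\chi=0$ are tangent to $F$. Otherwise their normal parts form a nonzero measurable invariant bundle over a set of positive measure. Choose an $\R^k$-invariant measure on its projectivization which covers the given measure. Let $h_a$ be the logarithmic derivative of the norm in the direction $a$. This is a bounded function, and by convexity the set $\{h_a>0\}$ is forward invariant. If it had positive measure, Birkhoff's theorem would give a positive exponent. So $h_a=0$ almost everywhere for all $a$. We obtain a bounded nonzero normal part, contrary to Lemma~\ref{L:bounded}.

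The kernels $\Pi_j$ of the nonzero exponents, their total multiplicities $m_j$, and the multiplicity $m_0$ of zero are measurable functions on $\widehat N$ invariant under $\R^{k-1}\times G_c$. Since $\gamma$ contracts $U$, they are $U$-invariant by Mautner's lemma, and hence constant almost everywhere. Define $E_j$ as in the statement. It is the kernel of an analytic quadratic form, so $\dim E_j\ge m_j$ everywhere.

Let $J_j\in E_j$ for $j\ge1$. For $a\in\Pi_i$ we have $\nabla_aJ_i=0$ and $R(J_i,a)a=0$. So the Jacobi equation gives $\partial_a^2\langle J_i,J_j\rangle=0$. The same holds for $a\in\Pi_j$. For $i\ne j$ these directions span $\R^k$, and so $\langle J_i,J_j\rangle$ is a polynomial.

If $\sum J_j$ is bounded on a line as in (i), it follows that each $J_j$ grows at most polynomially. Suppose $J_j\ne0$. Its norm is a convex function of one variable with polynomial growth. So there are arbitrarily large balls in $F$ on which this norm is at most twice its value at the center. Normalizing and passing to a limit in $TN$, we contradict Lemma~\ref{L:bounded}. So every $J_j$ is zero. This proves (i), and shows that the $E_j$ are independent. Since $\sum m_j=\dim N$, they have constant dimension and span $TN$.

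Finally, almost everywhere $E_i$ is spanned by vectors contracted by suitable elements of $\Pi_j$, while $\Pi_j$ acts isometrically on $E_j$. So a tensor as in (ii) vanishes almost everywhere, and hence everywhere.
\end{proof}

Let $\widetilde N$ be a component of the preimage of $N$ in the frame bundle of $X$, and let $H_N\subset\Gamma$ be its stabilizer. It acts cocompactly on $\widetilde N$. We will use the following observation several times.
\begin{equation}\label{E:unique}
\text{At most one flat of $\widetilde N$ is within bounded distance of a given flat.}
\end{equation}
Indeed, if $F$ is within bounded distance of $C$, then $C\subset P(F)=F$ and $\dim C\ge k$, so $F=C$.

\begin{prop}\label{P:closed}
The bundle $E_0$ is the tangent bundle of the $\R^k$-orbits, and there is a compact orbit $\mathcal O\subset N$. Moreover $U\ne1$, and $H_N$ is not virtually abelian.
\end{prop}

\begin{proof}
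By Proposition~\ref{P:split} the map from $N$ to the Grassmann bundle has constant rank. Along a connected piece of a fiber the frame rotates, while the space $E$ of normal fields stays the same. By part (i) of that proposition, $E$ determines the finite set of hyperplanes $\Pi_j$ in $F$. So these rotations fix the normal vector of every $\Pi_j$. In other words they are rotations of $C=\bigcap\Pi_j$, where $C=\R^k$ if $r=0$.

Suppose $C\ne0$. By Lemma~\ref{L:jacobi}(ii), the subflats in the direction $C$ of all flats in $\widetilde N$ are parallel. By Lemma~\ref{L:groups}(iii) the group $H_N$ preserves a flat. So by \eqref{E:unique} there is only one flat in $\widetilde N$, and it is closed. Lemmas~\ref{L:nondiscrete} and~\ref{L:U} now give $U\ne1$. But then $U$ moves this flat inside $\widetilde N$, which is a contradiction. So $C=0$, and the first statement follows.

Fix $v\notin\bigcup\Pi_j$ and a compact minimal set of the flow $\varphi_{tv}$. A linear flow over a compact minimal set with no nonzero bounded orbit is uniformly hyperbolic~\cite{SS}, and this applies to $E$. Cover a long, almost closed orbit segment by transversals to the $\R^k$-orbits. The holonomy maps between them are uniformly hyperbolic. So the proof of the Anosov closing lemma~\cite[6.4.15]{KH} gives a fixed point of their composition. We obtain $p\in N$ and $v'\ne0$, with direction close to that of $v$, such that $\varphi_{v'}p=p$.

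The closure of the orbit of $p$ is fixed by $\varphi_{v'}$. At each fixed point $d\varphi_{v'}$ has no eigenvalue of modulus one on $E$, so fixed points are isolated transversally to the orbits. Hence the orbit $\mathcal O$ of $p$ is compact.

Lemmas~\ref{L:nondiscrete} and~\ref{L:U} give $U\ne1$, so $\widetilde N$ contains two different flats. An infinite virtually abelian subgroup of $\Gamma$ has orbits within bounded distance of a flat. So by \eqref{E:unique} the group $H_N$ is not virtually abelian.
\end{proof}

The $U$-orbits give nonzero normal fields parallel along $L$. We number the hyperplanes so that these fields lie in $E_1$. We write $v$ for $v'$, so that $\varphi_v$ fixes $\mathcal O$ pointwise and is hyperbolic transversally to it.

\section{Symmetries of the Frame Bundle}\label{S:frames}

Write $p\sim_jp'$ if all $\Pi_j$-invariant analytic functions on $N$ agree at $p$ and $p'$. This is an analytic relation, and it is preserved by $\R^k$. Put
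\[
Z_j=\{p'\mid p'\sim_jp\text{ for some }p\in\mathcal O\},\qquad Z=Z_1\cap\dots\cap Z_r .
\]
These sets are compact, subanalytic and $\R^k$-invariant. By Proposition~\ref{P:split}(ii), a path tangent to $E_i$ which starts in $Z_j$ stays in $Z_j$, provided $i\ne j$.

\begin{lem}\label{L:nonisolated}
The orbit $\mathcal O$ is not isolated in $Z$.
\end{lem}

\begin{proof}
Suppose it is, and put $Z'=Z_2\cap\dots\cap Z_r$. By the inverse function theorem, any point $p'$ near $p\in\mathcal O$ is reached by a short path which runs first in $\mathcal O$, then tangent to $E_2,\dots,E_r$ up to a point $p''$, and finally tangent to $E_1$. We have $p''\in Z_1$. If $p'\in Z'$, then also $p''\in Z'$. So $p''\in Z$, and hence $p''\in\mathcal O$. Along a path tangent to $E_1$ the parallel class of the subflat of direction $\Pi_1$ does not change. Thus in a local lift to $X$ this class is constant on $Z'$ near $p$.

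Let $Z''$ be the set of points of $Z'$ near which this class is constant on $Z'$. Parallelism of nearby flats is an analytic condition, so $Z''$ is subanalytic. It is $\R^k$-invariant and contains a neighborhood of $\mathcal O$ in $Z'$. The $U$-orbits through $\mathcal O$ lie in $Z'$, and the flow along $c$ contracts them to $\mathcal O$. So they lie in the component of $Z''$ containing $\mathcal O$.

This component is a finite union of open simplices. Hence the stabilizer $H$ of a component of its preimage in $\widetilde N$ acts coboundedly on that component. The group $H$ preserves the parallel class above, so by Lemma~\ref{L:groups}(iii) it preserves a flat. Since $U\ne1$, this contradicts \eqref{E:unique}.
\end{proof}

Points of $Z\setminus\mathcal O$ close to $\mathcal O$ leave a fixed small neighborhood of $\mathcal O$ under $\varphi_{tv}$, in one of the two time directions. A limit of their exit points has a half orbit in the closure of that neighborhood. So after possibly replacing $v$ by $-v$, we have points
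\[
p\in\mathcal O,\quad p'\in Z\setminus\mathcal O\quad\text{with}\quad d(\varphi_{tv}p,\varphi_{tv}p')\to0
\]
exponentially as $t\to\infty$. We will show that a local symmetry takes $p$ to $p'$.

For $j\geq1$ let $g_j$ be the metric on $E_j$, and let $[\,\cdot\,,\cdot\,]_j$ be the $E_j$-component of the bracket. Define a connection on $E_j$ as follows.
\begin{enumerate}[\upshape i.]
\item Along the generator of $a\in\R^k$ it is $\mathcal L_a+\frac12g_j^{-1}\mathcal L_ag_j$, where $\mathcal L_a$ is the Lie derivative.
\item Along $\xi\in E_i$ with $i\ne0,j$ it is $\nabla_\xi\eta=[\xi,\eta]_j$.
\item Along $E_j$ it is given by the Koszul formula for $g_j$ and $[\,\cdot\,,\cdot\,]_j$.
\end{enumerate}
This connection is analytic and $\Pi_j$-invariant. It preserves $g_j$; in case (ii) this follows from Proposition~\ref{P:split}(ii).

Let $Q_j$ be the orthonormal frame bundle of $E_j$, and let $Q\to N$ be their fiber product. Its structure group is $K=\prod O(m_j)$. The compact manifold $Q$ has an analytic framing by the horizontal lifts $T_a$ of the generators of $\R^k$, the standard horizontal fields $B_j(e)$ for $e\in\R^{m_j}$, and the fundamental vertical fields. The fields $T_a$ commute, since on $Q_j$ those with $a\in\Pi_j$ preserve the connection. So $\varphi$ lifts to an action on $Q$ which commutes with $K$. By the \emph{invariants} of the framing we mean its structure functions and all their iterated derivatives along the framing.

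Let $\mathcal B_j$ consist of the components of all analytic, $\Pi_j$-invariant, equivariant maps from $Q_j$ to finite dimensional orthogonal representations of $O(m_j)$. Let $\mathcal B$ be the algebra of functions on $Q$ generated by the $\mathcal B_j$.

\begin{lem}\label{L:ode}
Let $I$ be the vector whose entries are $1$ and the invariants of order at most $n$. Then $T_vI=bI$ for a matrix $b$ with entries in $\mathcal B$.
\end{lem}

\begin{proof}
The fields $T_a$, $B_j(e)$ and the vertical fields project to $\Pi_j$-invariant fields on $Q_j$. The fields $B_i(e)$ with $i\ne j$ annihilate $\mathcal B_j$, by the contraction argument in the proof of Proposition~\ref{P:split}(ii). So $\mathcal B$ is closed under differentiation along the framing.

The field $T_v$ commutes with the $T_a$ and with the vertical fields. The horizontal part of $[T_v,B_j(e)]$ lies over $E_j$ and is determined by $\mathcal L_vg_j$. Its vertical part in $Q_i$ is the curvature of $E_i$ on the generator of $v$ and a vector of $E_j$. This vanishes for $i\ne j$ by Proposition~\ref{P:split}(ii), and it is $\Pi_j$-invariant for $i=j$. So all brackets with $T_v$ have coefficients in $\mathcal B$.

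For $n=0$ the lemma now follows from the Jacobi identity. The general case follows by induction from $T_v\xi=\xi T_v+[T_v,\xi]$ for fields $\xi$ of the framing.
\end{proof}

Fix $q\in Q$ over $p$. Then $\varphi_vq=q\kappa$ for some $\kappa\in K$. Replacing $v$ by a multiple, we may assume that $\kappa$ is in the identity component. Put $\psi(q')=\varphi_v(q')\kappa^{-1}$. Let $\mathcal S$ be the set of points $q'\in Q$ over $Z$ with $d(\varphi_{tv}q,\varphi_{tv}q')\to0$ as $t\to\infty$. Then $\psi(\mathcal S)=\mathcal S$.

The set $\mathcal S$ contains a point over $p'$. To see this, choose $q_n$ over $p'$ with $\varphi_{nv}q_n$ as close as possible to $\varphi_{nv}q$. The action is isometric on fibers and the convergence in $N$ is exponential, so the $q_n$ converge to such a point.

\begin{prop}\label{P:invariants}
All invariants of the framing are constant on $\mathcal S$.
\end{prop}

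\begin{proof}
Let $q'\in\mathcal S$ lie over $z\in Z$. If $f$ is a $\Pi_j$-invariant analytic function on $N$, then $t\mapsto f(\varphi_{tv}z)$ has period one, because $z\in Z_j$. It is asymptotic to the periodic function $t\mapsto f(\varphi_{tv}p)$, so the two are equal. Hence $z\sim_jp$ for all $j$.

Next let $\tau$ be one of the equivariant maps defining $\mathcal B_j$. The functions $\langle\tau\circ\varphi_{sv},\tau\circ\varphi_{tv}\rangle$ descend to $\Pi_j$-invariant functions on $N$, so they agree at $q$ and $q'$. Hence there is a linear isometry $A$ with $\tau(\varphi_{tv}q')=A\tau(\varphi_{tv}q)$ for all $t$. Let $t\to\infty$ through integers with $\kappa^t\to1$. The left side tends to $\tau(q)$, and the right side tends to $A\tau(q)=\tau(q')$. So the functions in $\mathcal B$ are constant on $\mathcal S$. Since $\mathcal B$ is invariant under the flow, $b(\varphi_{tv}q')$ does not depend on $q'\in\mathcal S$.

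By Lemma~\ref{L:ode} the curves
\[
\delta_{q'}(t)=I(\varphi_{tv}q')-I(\varphi_{tv}q),\qquad q'\in\mathcal S,
\]
all solve the same linear differential equation. So they span a finite dimensional space. Its elements are bounded on $\R$ and tend to zero as $t\to\infty$.

The map $I$ is equivariant for a representation of $K$, which is orthogonal for a suitable norm. Therefore $\delta_{q'}\mapsto\delta_{\psi(q')}$ is the shift by one followed by an orthogonal map. It is an isometry of our finite dimensional space for the supremum norm, so a sequence of its positive powers tends to the identity. It follows that $|\delta_{q'}(0)|\le\limsup_{t\to\infty}|\delta_{q'}(t)|=0$.
\end{proof}

\section{The Lattice}\label{S:lattice}

We recall Cartan's equivalence theorem for analytic framings. If all invariants agree at two points, then a local diffeomorphism preserving the framing takes one point to the other. Indeed, in exponential coordinates the framing is determined by the structure functions along the rays from the origin, and the Taylor coefficients of these functions are combinations of invariants.

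We also use three facts about lattices, for which we refer to~\cite{Ra, Ma}.
\begin{enumerate}[\upshape i.]
\item A cocompact lattice in a connected Lie group projects to a cocompact lattice in the quotient by the largest closed normal amenable subgroup. This quotient is semisimple, with trivial center and no compact factors.
\item A lattice in such a semisimple group $S$ is virtually a product of irreducible lattices, and its normalizer in $\operatorname{Aut}(S)$ is discrete.
\item A nontrivial normal subgroup of a higher rank lattice has finite index.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T:closing}]
The hypothesis says that $k\ge2$. We assume that $\Gamma$ does not contain $F_2\times\Z$ and use the notation above.

Replace $Q$ by the component of $q$. Let $\widetilde Q$ be its universal cover, and let $\Lambda=\pi_1(Q)$. The base point map lifts to a map $e\colon\widetilde Q\to X$ which is equivariant for a homomorphism $\theta\colon\Lambda\to\Gamma$. The group $H=\theta(\Lambda)$ has finite index in $H_N$, so it is not virtually abelian. By Lemma~\ref{L:groups}(ii) it has no nontrivial amenable normal subgroup.

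Let $\mathcal G$ be the Lie group of automorphisms of the framing of $\widetilde Q$. It acts freely and properly. The metric in which the framing is orthonormal is complete and analytic, so local automorphisms extend to elements of $\mathcal G$. By Cartan's theorem, the orbit of a lift $\tilde q$ of $q$ is the preimage of the compact set on which all invariants have the same values as at $q$. So $\Lambda$ is a cocompact lattice in $\mathcal G$. Its normal subgroup $\Lambda_0=\Lambda\cap\mathcal G^0$ is a cocompact lattice in $\mathcal G^0$.

We claim that $\theta(\Lambda_0)\ne1$. Take a point of $\mathcal S$ over $p'$ and apply a high power of $\psi$. We get $q'\in\mathcal S$, not over $\mathcal O$, whose whole forward orbit is very close to that of $q$. By Proposition~\ref{P:invariants}, its lift near $\tilde q$ is $g\tilde q$ for some $g\in\mathcal G^0$. The geodesics
\[
x(t)=e(\varphi_{tv}\tilde q),\qquad x'(t)=e(\varphi_{tv}g\tilde q)
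\]
satisfy $d(x(t),x'(t))\to0$ as $t\to\infty$. They are distinct, since asymptotic parallel frames along a single geodesic are equal. By convexity their distance tends to infinity as $t\to-\infty$.

Since $\psi$ is a composition of flows of the framing, it lifts to a map which commutes with $\mathcal G$. Choose $\lambda\in\Lambda$ with $\lambda\tilde q=\psi\tilde q$. Then
\[
d\bigl(e(\tilde q),e(\lambda^ng\lambda^{-n}\tilde q)\bigr)=d\bigl(x(-n),x'(-n)\bigr)\to\infty .
\]
So $e(\mathcal G^0\tilde q)$ is unbounded. Since $\theta(\Lambda_0)$ acts cocompactly on this set, the claim follows. In particular $\theta(\Lambda_0)$, which is normal in $H$, is not amenable.

Let $R$ be the largest closed normal amenable subgroup of $\mathcal G^0$, and let $S=\mathcal G^0/R$. The group $\Lambda\cap R$ is amenable and normal in $\Lambda$, so $\theta$ is trivial on it. Thus the restriction of $\theta$ to $\Lambda_0$ factors through a cocompact lattice of $S$. One of its irreducible factors $\Delta\subset S_1$ has nonamenable image in $\Gamma$. If $S_1$ has rank at least two, then $\Delta$ injects into $\Gamma$ by fact (iii), and we are done.

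Suppose that $S_1$ has rank one. A subgroup $\Lambda'\supset\Lambda_0$ of finite index in $\Lambda$ normalizes $S_1$. By fact (ii), the image of the conjugation map $\alpha\colon\Lambda'\to\operatorname{Aut}(S_1)$ is a cocompact lattice. So solvable subgroups of this image are virtually cyclic.

The part of $Q$ over the torus $\mathcal O$ has solvable fundamental group. This gives a solvable subgroup of $\Lambda'$ whose image under $\theta$ is $\Z^k$. Since $k\ge2$, this subgroup contains an element $\sigma$ with $\alpha(\sigma)=1$ and $\theta(\sigma)\ne1$. The commutators of $\sigma$ with lifts of elements of $\Delta$ lie in $\Lambda\cap R$. So $\theta(\sigma)$ centralizes the nonamenable image of $\Delta$. This contradicts Lemma~\ref{L:groups}(i) and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Proposition~\ref{P:large} shows that (i) implies (ii). Under (ii) the maximal flats of dimension at least two form an invariant family which is closed and discrete in the space of flats, and every flat of dimension at least two lies in one of them. So $X$ has isolated flats in the sense of~\cite{HK}, and (iii) follows from~\cite[Theorem~1.2.1]{HK}.

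Under (iii), a subgroup which is not virtually abelian is acylindrically hyperbolic. Such a group has finite center, and has infinite normal subgroups of infinite index~\cite{Os}. So it is neither $F_2\times\Z$ nor a higher rank lattice, and (iv) holds. Finally, (iv) implies (i) by Theorem~\ref{T:closing}.
\end{proof}

\end{document}
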